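\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\oY}{\overline{Y}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title{Exact controllability of the magnetohydrodynamic equations with a control in the induction equation only}
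\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the viscous and resistive incompressible MHD equations in dimensions two and three, with a localized electromotive force as the only control. The velocity feels this control only through the Lorentz force, which is quadratic, so the system linearized at rest is not controllable. We prove small-time local exact controllability to trajectories in every smooth bounded domain, and small-time global exact controllability to trajectories on the torus. Following an idea of Le Balc'h and Takahashi for odd couplings, we treat the coupling as a fictitious control and build this control, by duality, so that it has a regular root. Our coupling is even, and incompressibility is what makes up for its sign. The proof combines an observability inequality for the strain, a one-sided $L^p$ duality argument, and an oscillating magnetic field that realizes the square root.
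\end{abstract}

\tableofcontents

\section{Introduction}

Fix $T>0$ and $d\in\{2,3\}$. Throughout, $\Omega$ is either a bounded connected open subset of $\R^d$ of class $C^\infty$, with outer normal $\mathbf n$, or the torus $\T^d=\R^d/\Z^d$. The control region $\omega\subset\Omega$ is an arbitrary nonempty open set.

The velocity $u$, total pressure $\pi$ and magnetic field $B$ of a conducting fluid with viscosity $\nu>0$ and resistivity $\mu>0$ satisfy
\begin{equation}\label{mhd}
\left\{\begin{array}{ll}
\partial_tu-\nu\Delta u+(u\cdot\nabla)u+\nabla\pi=(B\cdot\nabla)B&\text{in }(0,T)\times\Omega,\\
\partial_tB-\mu\Delta B+(u\cdot\nabla)B-(B\cdot\nabla)u=\curl h&\text{in }(0,T)\times\Omega,\\
\dv u=\dv B=0&\text{in }(0,T)\times\Omega,\\
u=0,\quad B\cdot\mathbf n=0,\quad \curl B\times\mathbf n=0&\text{on }(0,T)\times\partial\Omega,\\
(u,B)(0,\cdot)=(u_0,B_0)&\text{in }\Omega.
\end{array}\right.
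\end{equation}
The control $h$ is an electromotive force supported in $\omega$. If $d=2$, it is a scalar, $\curl h=(\partial_2h,-\partial_1h)$, and the last boundary condition reads $\curl B=0$. On the torus there are no boundary conditions.

With a second control, a body force in the first equation, local exact controllability to trajectories was proved by Barbu, Hav\^arneanu, Popa and Sritharan \cite{BHPS03,BHPS05}. It was developed further in \cite{HPS07} and by Badra \cite{Bad14}. Rissel and Wang \cite{RW24} obtained global approximate controllability under Navier conditions. There are also results for ideal \cite{KNV22,Ris23}, non-resistive \cite{LSZ25} and compressible \cite{Tao26} MHD. In these works the velocity is acted on directly, by a force or through its boundary values.

Removing controls is a central question for fluid systems. For the Navier--Stokes and Boussinesq equations, see \cite{FGIP06,CG09} and the theorem of Coron and Lissy \cite{CL14}. For MHD, the question is whether the body force can be dropped, that is, whether the fluid can be steered by electromagnetic means alone. To our knowledge this was open, even for small data and the target $(0,0)$. The obstacle is that the coupling $(B\cdot\nabla)B$ disappears when one linearizes around a trajectory without magnetic field.

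The same obstacle occurs for two heat equations coupled by a power $y_1^N$. Coron, Guerrero and Rosier \cite{CGR10} treated $N=3$ by the return method. Le Balc'h \cite{LB19}, and then Le Balc'h and Takahashi \cite{LBT22}, treated all odd $N$. They regard $y_1^N$ as a fictitious control and obtain it by minimizing an $L^p$ functional, so that its $N$-th root is regular. For even $N$, the maximum principle rules out controllability of their system. We show that their idea nevertheless solves the problem for \eqref{mhd}, where $N=2$.

\subsection{Main results}

A \emph{trajectory} is a solution $(\overline u,\overline B)\in C^\infty([0,T]\times\overline\Omega)$ of the first four lines of \eqref{mhd} with $h=0$. Let $\mathcal H$ be the finite-dimensional space of fields that are divergence free, curl free and tangent to $\partial\Omega$. It is trivial if $\Omega$ is simply connected, and consists of the constants on $\T^d$. No control can change the projection of $B$ on $\mathcal H$ nor, on the torus, the mean of $u$.

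We therefore call $(u_0,B_0)\in H^1(\Omega)^{2d}$ \emph{admissible} if both fields are divergence free, $u_0=0$ and $B_0\cdot\mathbf n=0$ on $\partial\Omega$, and
\begin{equation}\label{compat}
B_0-\overline B(0)\perp\mathcal H,\qquad \int_\Omega(u_0-\overline u(0))\,dx=0\quad\text{if }\Omega=\T^d.
\end{equation}
Strong solutions are introduced in Definition \ref{strong}. The first result has no smallness assumption.

\begin{Theorem}\label{global}
Let $\Omega=\T^d$, let $n\geq1$, and let $(\overline u,\overline B)$ be a trajectory. For every admissible $(u_0,B_0)$ there is a control $h$ of class $C^n$, supported in $[0,T]\times\omega$, such that \eqref{mhd} has a strong solution on $[0,T]$ and
\begin{equation}\label{goal}
(u,B)(T,\cdot)=(\overline u,\overline B)(T,\cdot).
\end{equation}
\end{Theorem}

Some comments on this statement follow.
\begin{itemize}
\item The time $T$ and the region $\omega$ are arbitrary, and \eqref{compat} is necessary. In particular, every state with zero mean can be brought to rest. If $d=2$, one scalar control is enough.
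\item If $d=3$, the existence of the solution up to time $T$ is part of the conclusion.
\item The roles of the two equations cannot be exchanged. If $h=0$ and $B_0=0$, then $B\equiv0$ whatever force acts on the velocity.
\item For the Navier--Stokes equations with a body force, the corresponding result is due to Coron and Fursikov \cite{CF96} and to Fursikov and Imanuvilov \cite{FI99}.
\end{itemize}

\textbf{Strategy of the proof.}
The coupling equals $\dv(B\otimes B)$, so the natural fictitious control is $\dv R$, with $R$ a symmetric stress supported in $\omega$. Such a force has no resultant and no torque. We first approach the target by the return method \cite{Cor96,CF96,FI99}, with forces of zero resultant. We then cancel their torque, using that the torus is not invariant under rotations. Next we replace $R$ by a magnetic field. The remaining small error is removed by the following local result, which also holds with walls.

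\begin{Theorem}\label{local}
Let $\Omega$ be a smooth bounded domain or $\T^d$. Let $n\geq1$, $\alpha\in(0,1/2)$, and let $(\overline u,\overline B)$ be a trajectory. There are $\eps_*,C>0$ with the following property. For every admissible $(u_0,B_0)$ with
\[
\eps:=\norm{(u_0,B_0)-(\overline u,\overline B)(0)}_{H^1(\Omega)}\leq\eps_*,
\]
there is a control $h$, supported in $[0,T]\times\omega$, with $\norm{h}_{C^n}\leq C\eps^\alpha$, such that \eqref{mhd} has a strong solution on $[0,T]$ satisfying \eqref{goal}.
\end{Theorem}

\begin{itemize}
\item Compared with \cite{BHPS03,BHPS05,HPS07,Bad14}, the body force is removed. On the other hand, those papers allow less regular targets.
\item The exponent $\alpha$ cannot exceed $1/2$. Take the zero trajectory, $B_0=0$ and $u_0=\eps u_1$, where $u_1$ is a Stokes eigenfunction. The energy estimate bounds $(u,B)$ in $L^\infty(0,T;L^2)$ by $C(\eps+\norm h_{L^2})$. Testing the first equation with $u_1$, we see that $u(T)=0$ implies $\eps\leq C(\eps+\norm h_{L^2})^2$. Hence $\norm h_{L^2}\geq c\,\eps^{1/2}$ for small $\eps$.
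\item We do not prove a global result in the presence of walls. For $d=3$, we do not reduce the number of components of $h$.
\end{itemize}

\textbf{Strategy of the proof.}
There are four steps.

First, we observe the adjoint state $(\varphi,\psi)$ through the strain $D\varphi$ and through $\curl\psi$. We eliminate the pressure by differentiation, as in \cite{Gue07,CG09}, and combine parabolic and elliptic Carleman estimates, as in \cite{IPY09}. Only interior estimates are needed, because dissipation takes care of a thin layer along the wall.

Second, we adapt the $L^p$ duality of \cite{LB19,LBT22}. Our functional contains only the positive parts of finitely many quantities $e_k\cdot D\varphi\,e_k$. It is still coercive, because $D\varphi$ is trace free. Its minimizer gives a stress $R=\sum a_k^2\,e_k\otimes e_k$ with regular amplitudes $a_k$.

Third, we build a rapidly oscillating magnetic field $b$ such that $b\otimes b$ equals $R$ on average. This way of producing a stress comes from Nash \cite{Nas54} and De Lellis and Sz\'ekelyhidi \cite{DLS13}. Fast oscillations in a quadratic term were used for fluid control by Agrachev and Sarychev \cite{AS05}.

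Fourth, since this square root is only approximate, we repeat the construction on shrinking time intervals, in the tradition of \cite{LR95,LTT13}; see also \cite{Mar26}.

\subsection{Outline of the paper}
Section \ref{s2} sets up the equations and collects the estimates that do not involve control. Theorem \ref{local} is proved in Section \ref{s3}, and Theorem \ref{global} in Section \ref{s4}.

\section{Well-posedness and regularity results for the MHD equations}\label{s2}

We fix a trajectory $\oY=(\overline u,\overline B)$. After a translation and a reduction of $\omega$, we may assume that $\omega$ is a ball centred at $0$, of radius less than $1/4$, with $\overline\omega\subset\Omega$. The constants $c,C>0$ may depend on $\Omega,\omega,T,\nu,\mu,\oY$ and on regularity indices. They never depend on the subinterval $I=[t_0,t_1]$ of $[0,T]$ on which we work. Norms $C^k$ include time derivatives.

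\subsection{Functional spaces}

We write $(\nabla v)_{ij}=\partial_jv_i$, $(\dv\Sigma)_i=\sum_j\partial_j\Sigma_{ij}$ and $v\wedge w=v\otimes w-w\otimes v$. The symmetric and skew parts of $\nabla v$ are $Dv$ and $Wv$. If $\dv v=0$, then
\begin{equation}\label{DW}
\operatorname{tr}Dv=0,\qquad\Delta v=2\dv Dv=2\dv Wv.
\end{equation}
We have $\curl h=\dv E$ for a skew matrix $E$ whose entries are, up to sign, the components of $h$. From now on $E$ is the control. For $Y=(u,B)$, set
\[
\cT(Y,Y)=(u\otimes u-B\otimes B,\ B\wedge u),\qquad
\cN(Y)=\partial_tY-(\nu\Delta u,\mu\Delta B)+\dv\cT(Y,Y),
\]
and extend $\cT$ to a symmetric bilinear map. Its first component is a symmetric matrix and its second is a skew matrix. The evolution equations in \eqref{mhd} become $\cN(Y)=(-\nabla\pi,\dv E)$.

Let $H$ be the space of pairs $(v,b)\in L^2(\Omega)^{2d}$ of divergence-free fields tangent to $\partial\Omega$, with $b\perp\mathcal H$ and, on the torus, $\int v=0$. Let $\Pi$ be the orthogonal projection onto $H$, and let $V$ consist of the pairs in $H\cap H^1$ with $v=0$ on $\partial\Omega$. We use the following classical facts \cite{Tem01,ST83,Sch95}.
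\begin{itemize}
\item $\Pi$ is bounded on every $H^k$. Each component of an element of $H^\perp$ is the sum of a gradient and an element of $\mathcal H$, and so is annihilated by $W$.
\item The formula $\norm{(v,b)}_V^2=2\nu\norm{Dv}_{L^2}^2+2\mu\norm{Wb}_{L^2}^2$ defines a norm on $V$ equivalent to the $H^1$ norm.
\item The associated self-adjoint operator on $H$ is $A(v,b)=-\Pi(\nu\Delta v,\mu\Delta b)$. Its domain $\mathcal D(A)$ consists of the pairs in $V\cap H^2$ with $(Wb)\mathbf n=0$ on $\partial\Omega$. Moreover $\norm y_{H^{k+2}}\leq C_k\norm{Ay}_{H^k}$ for $k\geq0$.
\end{itemize}
Finally, $\cX(I)=L^2(I;\mathcal D(A))\cap H^1(I;H)\subset C(I;V)$ carries the norm
\[
\norm y_{\cX(I)}=\sup_I\norm y_V+\norm{Ay}_{L^2(I;H)}+\norm{y'}_{L^2(I;H)}.
\]

\subsection{Linearized system}

Set $K(t)y=2\Pi\dv\cT(\oY(t),y)$. For $y\in V$ and $\Phi=(\varphi,\psi)\in V$, all fields are tangent to $\partial\Omega$, so
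\[
\langle Ky,\Phi\rangle=-2\int_\Omega\cT(\oY,y):Z\,dx,\qquad Z:=(D\varphi,W\psi).
\]
Thus $K^*\Phi=\Pi(MZ)$, where $M(t,x)$ is a smooth matrix. It is important that only $Z$ appears here. The linearized system and its adjoint are
\begin{gather}
y'+Ay+Ky=F,\qquad y(t_0)=y_0,\label{lin}\\
-\Phi'+A\Phi+\Pi(MZ)=0,\qquad\Phi(t_1)=\Phi_1\in H.\label{adj}
\end{gather}

\begin{Lemma}\label{linest}
These problems are well posed, and the following estimates hold.
\begin{enumerate}
\item $\norm y_{\cX(I)}\leq C(\norm{y_0}_V+\norm F_{L^2(I;H)})$. If $F=0$, then $\norm{y(t_1)}_V\leq C(t_1-t_0)^{-1/2}\norm{y_0}_H$.
\item $\sup_I\norm\Phi_H\leq C\norm{\Phi_1}_H$, and $\frac{d}{dt}\norm\Phi_V^2\geq\norm{A\Phi}_H^2-C\norm\Phi_V^2$ for $t<t_1$.
\item For every $k$ there is $m_k$ such that $\norm\Phi_{C^k([t_0,t_1-\theta]\times\overline\Omega)}\leq C_k\theta^{-m_k}\norm{\Phi_1}_H$ for $0<\theta<t_1-t_0$.
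\end{enumerate}
\end{Lemma}

\begin{proof}
The operators $K$ and $K^*$ are bounded from $V$ to $H$. Items 1 and 2 are therefore the usual energy estimates, obtained by testing with the solution and with $A$ applied to it.

The time derivative $\Phi^{(j)}$ solves the adjoint equation with a source bounded in $H$ by $C\sum_{i<j}\|\Phi^{(i)}\|_V$. Multiply it by a cutoff in time and apply the backward version of item 1. By induction, every $\Phi^{(j)}$ is bounded in $\cX([t_0,t_1-\theta])$, and each step costs a power of $\theta^{-1}$. Elliptic regularity gives
\[
\|\Phi^{(j)}\|_{H^{k+2}}\leq C\|\Phi^{(j+1)}\|_{H^k}+C\sum_{i\leq j}\|\Phi^{(i)}\|_{H^{k+1}}.
\]
Item 3 follows by induction on $k$ and Sobolev embedding.
\end{proof}

\subsection{Nonlinear system}

The admissible data are exactly the elements of $\oY(0)+V$.

\begin{Definition}\label{strong}
Let $E$ be skew, of class $C^1$ and supported in $I\times\omega$. A strong solution on $I$ is a function $Y\in\oY+\cX(I)$ such that $\Pi\cN(Y)=(0,\dv E)$.
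\end{Definition}

This is equivalent to \eqref{mhd}. Indeed, if $\Sigma$ is skew and $\Sigma\mathbf n=0$ on $\partial\Omega$, then $\dv\Sigma$ is orthogonal to gradients and to $\mathcal H$. This applies to $WB$, $B\wedge u$ and $E$, so $\Pi$ does not alter the induction equation. It also explains the first condition in \eqref{compat}.

Strong solutions exist for a short time, are unique, and continue as long as their $H^1$ norm stays bounded \cite{ST83}. This rests on the inequalities
\begin{equation}\label{prod}
\norm{\dv\cT(Y,y)}_{L^2}\leq C\norm Y_{H^2}\norm y_V,\qquad
\norm{\dv\cT(y,y)}_{L^2}\leq C\norm y_V^{3/2}\norm{Ay}_H^{1/2}.
\end{equation}
We need stability around approximate solutions that may oscillate.

\begin{Lemma}\label{stab}
For every $L>0$ there are $c,C>0$ with the following property. Let $\sigma\geq1$, let $E$ be as in Definition \ref{strong}, and let $Y^a=Y^\flat+\Theta\in\oY+\cX(I)$ satisfy
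\[
\|Y^\flat\|_{L^2(I;H^2)}+\norm\Theta_{L^\infty}+\sigma^{-1}\norm{\nabla\Theta}_{L^\infty}\leq L,\qquad
\norm{\Pi\cN(Y^a)-(0,\dv E)}_{L^2(I;H)}\leq\eps.
\]
If $\sigma\eps^2\leq c$, then the strong solution $Y$ with control $E$ and $Y(t_0)=Y^a(t_0)$ exists on $I$, and
\[
\norm{Y-Y^a}_{L^2(I;V)}\leq C\eps,\qquad\norm{Y-Y^a}_{\cX(I)}\leq C\sigma\eps.
\]
\end{Lemma}

\begin{proof}
The difference $r=Y-Y^a$ vanishes at $t_0$ and solves $r'+Ar+\Pi\dv\cT(2Y^a+r,r)=G$, with $\norm G_{L^2(I;H)}\leq\eps$. Since $\langle\dv\cT(r,r),r\rangle=0$, an integration by parts gives
\[
\tfrac{d}{dt}\norm r_H^2+\norm r_V^2\leq C\norm{Y^a}_{L^\infty(\Omega)}^2\norm r_H^2+C\norm G_H^2.
\]
Hence $\sup\norm r_H^2+\int\norm r_V^2\leq C\eps^2$. Testing with $Ar$ and using \eqref{prod}, we get
\[
\tfrac{d}{dt}\norm r_V^2+\norm{Ar}_H^2\leq C\big(1+\|Y^\flat\|_{H^2}^2+\norm r_V^4\big)\norm r_V^2+C\sigma^2\norm r_H^2+C\norm G_H^2.
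\]
As long as $\int_{t_0}^t\norm r_V^4\leq1$, Gr\"onwall's lemma and the equation bound $r$ by $C\sigma\eps$ in $\cX([t_0,t])$. Then $\int_{t_0}^t\norm r_V^4\leq C\sigma^2\eps^4\leq1/2$ if $c$ is small. A continuity argument completes the proof.
\end{proof}

\section{Proof of Theorem \ref{local}}\label{s3}

\subsection{An interior Carleman estimate}

If $\Omega$ is a bounded domain, let $\cO=\Omega$. If $\Omega=\T^d$, let $\cO$ be an open ball of $\R^d$ containing $[-1/2,1/2]^d$, and extend functions periodically. Choose concentric balls $\omega_0\Subset\omega_1\Subset\omega$. By \cite{FI96}, there is $\eta\in C^\infty(\overline\cO)$ with
\[
0<\eta\leq1\text{ in }\cO,\qquad\eta=0\text{ on }\partial\cO,\qquad\nabla\eta\neq0\text{ in }\overline\cO\setminus\omega_0.
\]
Let $\gamma:[0,1]\to[0,1]$ be smooth, equal to $0$ on $[1/3,2/3]$ and to $1$ outside $(1/4,3/4)$. For $0<\tau\leq1\leq\lambda$, define on $[0,\tau]\times\overline\cO$
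\[
\ell=\eta(x)-\gamma(t/\tau),\qquad\rho=\tau^{-1}e^{\lambda(2+\ell)},\qquad\xi=\lambda\rho\geq\lambda^2/\tau,
\]
and set
\[
\cI_j(q)=\iint e^{2\rho}\xi^j\big(\xi^3|q|^2+\xi|\nabla q|^2+\xi^{-1}|\nabla^2q|^2\big).
\]
The next estimate is of classical type. We prove it because we need the same weight for the heat operator and for the Laplacian.

\begin{Lemma}\label{carl}
Let $P=\kappa\partial_t+\Delta$ with $\kappa\in\{0,1/\nu,1/\mu\}$. There are $C$ and $\lambda_0$ such that, for $\lambda\geq\lambda_0$, $\tau\leq1$, $j\in\{0,1\}$ and $q\in C_c^\infty((0,\tau)\times(\cO\setminus\overline{\omega_0}))$,
\[
\lambda\,\cI_j(q)\leq C\iint e^{2\rho}\xi^j|Pq|^2.
\]
\end{Lemma}

\begin{proof}
In this proof, constants do not depend on $\lambda$. Put $w=e^\rho q$ and $Q=|\nabla\rho|^2-\kappa\partial_t\rho$. Then $e^\rho Pq=P_1w+P_2w$, where
\[
P_1w=\Delta w+Qw,\qquad P_2w=\kappa\partial_tw-2\nabla\rho\cdot\nabla w-(\Delta\rho)w.
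\]
Integration by parts gives
\[
2\iint P_1w\,P_2w=\iint4\nabla^2\rho(\nabla w,\nabla w)+\big(4\nabla^2\rho(\nabla\rho,\nabla\rho)-\Delta^2\rho-4\kappa\nabla\rho\cdot\nabla\partial_t\rho+\kappa^2\partial_t^2\rho\big)w^2.
\]
We have $\nabla\rho=\xi\nabla\eta$ and $\nabla^2\rho=\xi(\lambda\nabla\eta\otimes\nabla\eta+\nabla^2\eta)$. Since $\xi\geq\lambda^2/\tau$, the last three terms in the bracket are $O(\xi^3)$, and $|Q|\leq C\xi^2$. Therefore
\begin{equation}\label{c1}
\iint e^{2\rho}|Pq|^2\geq\iint|P_1w|^2+(c\lambda-C)\iint\xi^3w^2-C\iint\xi|\nabla w|^2.
\end{equation}
From $\iint\xi|\nabla w|^2=\iint\big(-\xi w\Delta w+\frac12w^2\Delta\xi\big)$ and $\Delta w=P_1w-Qw$, we also obtain
\begin{equation}\label{c2}
\iint\big(\xi|\nabla w|^2+\xi^{-1}|\Delta w|^2\big)\leq C\lambda^{-2}\iint|P_1w|^2+C\iint\xi^3w^2.
\end{equation}
The Hessian and the Laplacian of $\xi^{-1/2}w$ have the same $L^2$ norm, so we may replace $\Delta w$ by $\nabla^2w$ in \eqref{c2}. For large $\lambda$, \eqref{c1} and \eqref{c2} then give the case $j=0$.

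For $j=1$, apply the case $j=0$ to $\xi^{1/2}q$. We have $\cI_1(q)\leq C\cI_0(\xi^{1/2}q)$ and $|[P,\xi^{1/2}]q|\leq C(\xi|\nabla q|+\xi^{3/2}|q|)$. The commutator contributes at most $C\cI_1(q)$, which is absorbed for large $\lambda$.
\end{proof}

\subsection{An observability inequality for the strain}

The observation $Z=(D\varphi,W\psi)$ does not see rigid motions of $\varphi$ in $\omega$. We avoid this difficulty by working with a closed system for $Z$ and $\Delta\varphi$. A small remainder is allowed in the inequality.

\begin{Proposition}\label{obs}
Let $t_1=t_0+\tau$ and $I'=[t_0+\tau/4,t_0+3\tau/4]$. If $\tau$ is small enough, every solution of \eqref{adj} satisfies
\[
\norm{\Phi(t_0)}_H\leq e^{C/\tau}\norm Z_{L^2(I'\times\omega_1)}+e^{-c\tau^{-1/3}}\norm{\Phi_1}_H.
\]
\end{Proposition}

\begin{proof}
We shift time so that $t_0=0$. Set $\delta=\tau^{2/3}$ and $\cO'=\{x\in\cO:\eta(x)>3\delta\}$.

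\emph{Step 1: the interior.}
By \eqref{adj}, $\partial_t\Phi+(\nu\Delta\varphi,\mu\Delta\psi)-MZ$ takes values in $H^\perp$. We apply $2\dv W$ to its first component and $W$ to its second. With $X=\Delta\varphi=2\dv D\varphi$, we obtain from \eqref{DW}
\begin{equation}\label{closed}
(\nu^{-1}\partial_t+\Delta)X=\mathcal P_2Z,\qquad\Delta(D\varphi)=DX,\qquad(\mu^{-1}\partial_t+\Delta)W\psi=\mathcal P_1Z.
\end{equation}
Here $\mathcal P_k$ is a differential operator in $x$ of order $k$ with smooth bounded coefficients.

Let $\zeta=\zeta_0(\ell/\delta)\zeta_1(x)$, where $\zeta_0,\zeta_1$ are smooth, $\zeta_0=0$ on $(-\infty,1]$, $\zeta_0=1$ on $[2,\infty)$, $\zeta_1=0$ near $\overline{\omega_0}$, and $1-\zeta_1\in C_c^\infty(\omega_1)$. Then $\zeta$ is compactly supported in $I'\times(\cO\setminus\overline{\omega_0})$. Write $|Z|_k=\sum_{i\leq k}|\nabla^iZ|$. The functions $\zeta X$ and $\zeta Z$ satisfy \eqref{closed} up to commutators. These are bounded by $\tau^{-C}|Z|_2$ and supported in
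\[
\Gamma=\{\delta\leq\ell\leq2\delta\}\cup(I'\times\omega_1)\subset I'\times\cO.
\]
We apply Lemma \ref{carl} with $j=0$ to the first equation and with $j=1$ to the other two:
\[
\lambda\big(\cI_0(\zeta X)+\cI_1(\zeta Z)\big)\leq C\iint e^{2\rho}\big(|\zeta Z|_2^2+\xi|\nabla(\zeta X)|^2+\xi|\zeta Z|_1^2\big)+\tau^{-C}\iint_\Gamma e^{2\rho}\xi|Z|_2^2.
\]
The first term on the right is at most $C(\cI_0(\zeta X)+\cI_1(\zeta Z))$, with $C$ independent of $\lambda$. We fix $\lambda$ large enough to absorb it.

On $[\tau/3,2\tau/3]\times(\cO'\setminus\omega_1)$ we have $\zeta=1$ and $\ell>3\delta$. There, $\rho$ exceeds its maximum over $\{\ell\leq2\delta\}$ by at least $\delta/\tau=\tau^{-1/3}$. Hence
\[
\int_{\tau/3}^{2\tau/3}\norm Z_{L^2(\cO')}^2\leq\tau^{-C}e^{-2\tau^{-1/3}}\int_{I'}\norm Z_{H^2(\cO)}^2+e^{C/\tau}\int_{I'}\norm Z_{H^2(\omega_1)}^2.
\]
By Lemma \ref{linest}, $\norm Z_{H^4(\cO)}\leq\tau^{-C}\norm{\Phi_1}_H$ on $I'$. Using $\norm Z_{H^2(\omega_1)}^2\leq C\norm Z_{L^2(\omega_1)}\norm Z_{H^4(\omega_1)}$ and Young's inequality, we find for small $\tau$
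\begin{equation}\label{inner}
\int_{\tau/3}^{2\tau/3}\norm Z_{L^2(\cO')}^2\leq e^{C/\tau}\norm Z_{L^2(I'\times\omega_1)}^2+e^{-\tau^{-1/3}}\norm{\Phi_1}_H^2.
\end{equation}

\emph{Step 2: the layer along the wall.}
In a bounded domain, the trace inequality on the level sets of $\eta$ gives $\int_{\Omega\setminus\cO'}|Z|^2\leq C\delta\norm Z_{L^2(\Omega)}\norm Z_{H^1(\Omega)}$. Since $\norm Z_{L^2(\Omega)}$ is equivalent to $\norm\Phi_V$, it follows that
\[
\norm\Phi_V^2\leq C\norm Z_{L^2(\cO')}^2+C\delta^2\norm{A\Phi}_H^2.
\]
This also holds on the torus, because $\cO'$ contains a period cell when $\delta$ is small. With item 2 of Lemma \ref{linest}, we obtain for small $\delta$
\[
\tfrac{d}{dt}\norm\Phi_V^2\geq c\delta^{-2}\norm\Phi_V^2-C\delta^{-2}\norm Z_{L^2(\cO')}^2.
\]
As $\tau\delta^{-2}=\tau^{-1/3}$, integration yields
\[
\norm{\Phi(\tau/3)}_V^2\leq e^{-c\tau^{-1/3}}\norm{\Phi(2\tau/3)}_V^2+C\delta^{-2}\int_{\tau/3}^{2\tau/3}\norm Z_{L^2(\cO')}^2.
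\]
We conclude with \eqref{inner} and the bounds $\norm{\Phi(0)}_H\leq C\norm{\Phi(\tau/3)}_V$ and $\norm{\Phi(2\tau/3)}_V\leq\tau^{-C}\norm{\Phi_1}_H$.
\end{proof}

\subsection{Controllability of the linearized system by sums of squares}

Let $(\mathbf e_i)$ be the canonical basis of $\R^d$. Denote by $e_1,\dots,e_{d^2}$ the vectors $\mathbf e_i$ and $\mathbf e_i\pm\mathbf e_j$, $i<j$. The matrices $e_k\otimes e_k$ span the symmetric matrices, and
\begin{equation}\label{sum}
\sum_ke_k\otimes e_k=(2d-1)\operatorname{Id}.
\end{equation}
If $S$ is symmetric and trace free, the numbers $e_k\cdot Se_k$ therefore add up to zero. If none of them is positive, they all vanish, and $S=0$. By compactness,
\begin{equation}\label{oneside}
|S|\leq C\sum_k(e_k\cdot Se_k)_+\qquad\text{for all symmetric trace-free }S.
\end{equation}
This is the reason why an even coupling is not an obstruction here. For $a=(a_k)$ we write
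\[
R(a)=\sum_ka_k^2\,e_k\otimes e_k.
\]
The following result is the counterpart of the odd controls of \cite{LB19,LBT22}.

\begin{Proposition}\label{squares}
Let $N\geq1$, and let $I=[t_0,t_0+2\tau]\subset[0,T]$ with $\tau$ small enough. For every $y_0\in V$ there are amplitudes $a$ and a skew matrix field $E_0$, of class $C^N$ and compactly supported in $(t_0,t_0+\tau)\times\omega$, such that the solution of \eqref{lin} with $F=\Pi(\dv R(a),\dv E_0)$ satisfies
\[
\norm a_{C^N}^2+\norm{E_0}_{C^N}+\norm y_{\cX(I)}\leq e^{C/\tau}\norm{y_0}_V,\qquad
\norm{y(t_0+2\tau)}_V\leq e^{-c\tau^{-1/3}}\norm{y_0}_V.
\]
\end{Proposition}

\begin{proof}
By positive homogeneity we may assume $\norm{y_0}_H=1$. Let $\chi=\chi_1((t-t_0)/\tau)\chi_2(x)$, where $\chi_1\in C_c^\infty(0,1)$ and $\chi_2\in C_c^\infty(\omega)$ are fixed and $\chi=1$ on $I'\times\omega_1$. Let $\theta=e^{-c\tau^{-1/3}}$ be the factor in Proposition \ref{obs}, and let $p=2N+3$. For $\Phi_1\in H$, solve \eqref{adj} on $[t_0,t_0+\tau]$ and set
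\[
J(\Phi_1)=\frac1p\iint\chi^2\sum_k(e_k\cdot D\varphi\,e_k)_+^p+\frac12\iint\chi^2|W\psi|^2-\langle y_0,\Phi(t_0)\rangle.
\]
This functional is convex, and it is of class $C^1$ by Lemma \ref{linest}.

Denote the two double integrals by $s_1^p$ and $s_2^2$. By \eqref{DW}, \eqref{oneside} and H\"older's inequality, $\norm Z_{L^2(I'\times\omega_1)}\leq C(s_1+s_2)$. Proposition \ref{obs} then gives
\[
J(\Phi_1)+2\theta\norm{\Phi_1}_H\geq\frac{s_1^p}p+\frac{s_2^2}2-e^{C/\tau}(s_1+s_2)+\theta\norm{\Phi_1}_H\geq\theta\norm{\Phi_1}_H-e^{C'/\tau}.
\]
So the left-hand side has a minimizer $\widehat\Phi_1$. Comparison with $\Phi_1=0$ shows that $\|\widehat\Phi_1\|_H\leq e^{C/\tau}$, and minimality gives $\|J'(\widehat\Phi_1)\|_H\leq2\theta$. Let $(\widehat\varphi,\widehat\psi)$ be the corresponding adjoint state, and define
\[
a_k=\chi\,(e_k\cdot D\widehat\varphi\,e_k)_+^{N+1},\qquad E_0=\chi^2W\widehat\psi.
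\]
The function $s\mapsto s_+^{N+1}$ is of class $C^N$, so Lemma \ref{linest} gives the bounds on $a$, $E_0$ and $y$. Since $p-1=2(N+1)$, the duality between \eqref{lin} and \eqref{adj} reads
\[
\langle J'(\widehat\Phi_1),\Phi_1\rangle=\iint\big(R(a):D\varphi+E_0:W\psi\big)-\langle y_0,\Phi(t_0)\rangle=-\langle y(t_0+\tau),\Phi_1\rangle.
\]
Thus $\norm{y(t_0+\tau)}_H\leq2\theta$. The evolution is free afterwards, so $\norm{y(t_0+2\tau)}_V\leq C\tau^{-1/2}\theta$. This proves the last estimate, with a smaller $c$.
\end{proof}

\subsection{A square root for the Lorentz force}

We now replace the stress $R(a)$ by a magnetic field of the size of $a$. Its interaction with the background field is linear in $a$, and hence much larger than $R(a)$ when $a$ is small. We cancel this interaction to high order with a velocity corrector.

\begin{Proposition}\label{root}
Let $Y^\sharp=(u^\sharp,B^\sharp)$ be smooth and divergence free on $I\times\overline\Omega$. Let $m,n\geq1$ and $L>0$. There are $N\geq n$ and $C>0$, depending on these data, with the following property. Let $\sigma\geq1$, and let $a$ be compactly supported in $(t_0,t_1)\times\omega$, with $\mathfrak a:=\norm a_{C^N}\leq L$. Then there are $\Theta\in\cX(I)$, a scalar $q$, a vector $g$ and a skew matrix $E_1$, all supported in the support of $a$, such that
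\begin{equation}\label{rooteq}
\cN(Y^\sharp+\Theta)=\cN(Y^\sharp)+\big(-\dv R(a)+\nabla q+g,\ \dv E_1\big)
\end{equation}
and
\[
\norm\Theta_{C^j}\leq C\sigma^j\mathfrak a\quad(j=0,1,2),\qquad
\norm{E_1}_{C^n}\leq C\sigma^{n+1}\mathfrak a,\qquad
\norm g_{L^\infty}\leq C(\sigma^{-1}\mathfrak a^2+\sigma^{-m}\mathfrak a).
\]
\end{Proposition}

\begin{proof}
Choose $z_k\in\R^d$ with $z_k\perp e_k$ and $|z_k|=k$. Let $\Xi$ be the set of nonzero vectors of the form $\pm z_k$ or $\pm z_k\pm z_l$. By a \emph{wave of order $j$} we mean a finite sum of terms
\[
\sigma^if(t,x)e^{\ii\sigma z\cdot x},\qquad i\leq j,\quad z\in\Xi.
\]
Here $f$ is a polynomial in $a$ and its derivatives, without constant term, whose coefficients are smooth and independent of $a$ and $\sigma$. Such a wave is supported in the support of $a$. Its $C^r$ norm is at most $C\sigma^{j+r}\mathfrak a$ if $N$ is large enough. Only finitely many waves and norms occur below, and this determines $N$.

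\emph{Step 1: the magnetic field.} Set
\[
\Lambda=\frac{\sqrt2}\sigma\sum_k\frac{a_k}{|z_k|^2}\sin(\sigma z_k\cdot x)\,e_k\wedge z_k,\qquad b=\dv\Lambda.
\]
Since $(e_k\wedge z_k)z_k=|z_k|^2e_k$, we have
\[
b=\sum_k\Big(\sqrt2\,a_ke_k\cos(\sigma z_k\cdot x)+\sigma^{-1}\widetilde a_k\sin(\sigma z_k\cdot x)\Big),\qquad
\widetilde a_k=\frac{\sqrt2}{|z_k|^2}(e_k\wedge z_k)\nabla a_k.
\]
As $z_k\neq\pm z_l$ for $k\neq l$, expanding the products gives
\begin{equation}\label{lorentz}
\dv\big(b\otimes b+B^\sharp\otimes b+b\otimes B^\sharp\big)=\dv R(a)+g_0+G.
\end{equation}
Here $g_0=\frac12\sigma^{-2}\dv\sum_k\widetilde a_k\otimes\widetilde a_k$, and $G$ is a real wave of order $1$.

\emph{Step 2: the velocity corrector.}
Let $\mathcal Lw=\partial_tw-\nu\Delta w+\dv(u^\sharp\otimes w+w\otimes u^\sharp)$. Given one vector-valued term $G_*=\sigma^jfe^{\ii\sigma z\cdot x}$, put
\[
w_*=\dv\Big(\frac{\sigma^{j-3}}{\ii\nu|z|^4}\,(f\wedge z)\,e^{\ii\sigma z\cdot x}\Big),\qquad
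q_*=\ii\sigma^{j-1}\frac{f\cdot z}{|z|^2}\,e^{\ii\sigma z\cdot x}.
\]
Then $w_*$ has order $j-2$. The terms of order $j$ in $\mathcal Lw_*$ and in $\nabla q_*$ are, respectively,
\[
\sigma^j\Big(f-\frac{f\cdot z}{|z|^2}z\Big)e^{\ii\sigma z\cdot x}\qquad\text{and}\qquad-\sigma^j\frac{f\cdot z}{|z|^2}z\,e^{\ii\sigma z\cdot x}.
\]
So $\mathcal Lw_*-\nabla q_*-G_*$ is a wave of order $j-1$. We apply this to each term of $G$, then to the remainder, $m+1$ times in all, and take real parts. We obtain a scalar $q$ and a wave $w$ of order $-1$, which is the divergence of a skew matrix, such that $g_1:=\mathcal Lw-\nabla q-G$ has order $-m$.

\emph{Step 3: conclusion.}
Let $\Theta=(w,b)$. Both components are divergences of compactly supported skew matrices, so $\Theta\in\cX(I)$. By \eqref{lorentz}, identity \eqref{rooteq} holds with
\[
g=g_1-g_0+\dv(w\otimes w),\qquad E_1=\partial_t\Lambda-\mu\Delta\Lambda+b\wedge(u^\sharp+w)+B^\sharp\wedge w.
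\]
The estimates follow because $\Lambda$, $b$, $w$ and $g_1$ have orders $-1$, $0$, $-1$ and $-m$.
\end{proof}

\subsection{An iteration in time}

\begin{proof}[Proof of Theorem \ref{local}]
Choose $\beta>0$ with $(n+1)\beta<1/2-\alpha$, so that $\beta<1/4$, and choose an integer $m\geq1/\beta$. Let $N$ be given by Proposition \ref{root} for $Y^\sharp=\oY$ on $[0,T]$ and $L=1$. Set
\[
\tau_j=j^{-6/5},\qquad\eps_j=\exp(-j^{4/3}),\qquad\sigma_j=\eps_j^{-\beta}.
\]
Then $\sum\tau_j<\infty$, and $e^{C/\tau_j}=\eps_j^{-o(1)}$ as $j\to\infty$.

\emph{Step 1: one time interval.}
Let $j$ be large and $I=[t_0,t_0+2\tau_j]\subset[0,T]$. Suppose that $Y(t_0)=\oY(t_0)+y_0$ with $\norm{y_0}_V\leq\eps_j$. Proposition \ref{squares} gives $a$, $E_0$ and $y$ with
\[
\norm a_{C^N}\leq\eps_j^{1/2-o(1)},\qquad\norm{E_0}_{C^N}+\norm y_{\cX(I)}\leq\eps_j^{1-o(1)}.
\]
Proposition \ref{root} with $\sigma=\sigma_j$ then gives $\Theta$, $g$ and $E_1$. Set $Y^a=\oY+y+\Theta$ and $E=E_0+E_1$. When we add \eqref{lin} to the projection of \eqref{rooteq}, the fictitious stress cancels:
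\[
\Pi\cN(Y^a)-(0,\dv E)=\Pi\big((g,0)+\dv\cT(2\Theta+y,y)\big).
\]
By the bounds on $g$ and $\Theta$ and by \eqref{prod}, the norm of the right-hand side in $L^2(I;H)$ is at most
\[
\eps_j^{-o(1)}\big(\eps_j^{1+\beta}+\eps_j^{3/2}+\eps_j^{3/2-\beta}+\eps_j^2\big)\leq\eps_j^{1+\beta/2}.
\]
Moreover $\norm\Theta_{C^2}\leq\eps_j^{1/2-2\beta-o(1)}\leq1$. We may thus apply Lemma \ref{stab} with $Y^\flat=\oY+y$ and with its parameter $\sigma$ equal to $1$. The solution $Y$ with control $E$ exists on $I$, and $\norm{Y-Y^a}_{\cX(I)}\leq C\eps_j^{1+\beta/2}$. Since $\Theta$ vanishes at both ends of $I$,
\begin{equation}\label{step}
\norm{(Y-\oY)(t_0+2\tau_j)}_V\leq e^{-cj^{2/5}}\eps_j+C\eps_j^{1+\beta/2}\leq\eps_{j+1}.
\end{equation}
The last inequality holds for large $j$ because $\eps_{j+1}\geq\eps_je^{-2j^{1/3}}$. We also have
\begin{equation}\label{cost}
\norm E_{C^n}+\norm{Y-\oY}_{\cX(I)}\leq\eps_j^{1/2-(n+1)\beta-o(1)}\leq\eps_{j+1}^\alpha.
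\end{equation}
All of this holds for $j\geq j_0$, where $j_0$ does not depend on $t_0$ or $y_0$.

\emph{Step 2: concatenation.}
Increase $j_0$ so that $\sum_{j\geq j_0}2\tau_j<T/2$. Suppose that $0<\norm{Y(0)-\oY(0)}_V\leq\eps_{j_0}$, and choose $j_1\geq j_0$ such that this norm lies in $(\eps_{j_1+1},\eps_{j_1}]$. By \eqref{step}, we can apply Step 1 on consecutive intervals, with $j=j_1,j_1+1,\dots$ These intervals accumulate at a time $T_*<T$.

By \eqref{cost}, the sum of the controls converges in $C^n$. Their supports are disjoint, so its norm is at most $\eps_{j_1+1}^\alpha\leq\norm{Y(0)-\oY(0)}_V^\alpha$. Again by \eqref{cost}, $Y-\oY$ belongs to $\cX([0,T_*])$ and vanishes at $T_*$. We finish by setting $E=0$ and $Y=\oY$ on $[T_*,T]$.
\end{proof}

The same proof works from any initial time in $[0,T/2]$, with the same radius $\eps_{j_0}$.

\section{Proof of Theorem \ref{global}}\label{s4}

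In this section $\Omega=\T^d$. We first prove global approximate controllability with a fictitious stress.

\begin{Proposition}\label{approx}
Let $Y^0=(u^0,B^0)$ and $Y^1=(u^1,B^1)$ be smooth and divergence free, with the same mean, and let $\theta>0$. There are $t_1\in(0,\theta)$ and a smooth divergence-free $Y^\sharp$ on $[0,t_1]\times\T^d$ such that
\[
\cN(Y^\sharp)=(\dv R+\nabla q,\dv E),\qquad Y^\sharp(0)=Y^0,\qquad\|Y^\sharp(t_1)-Y^1\|_V<\theta.
\]
Here $R$ is symmetric, $E$ is skew, and both are smooth and compactly supported in $(0,t_1)\times\omega$.
\end{Proposition}

\begin{proof}
By a \emph{forced solution} we mean a smooth divergence-free solution of
\begin{equation}\label{forced}
\cN(Y)=(f+\nabla q,\dv E),\qquad\int f(t,x)\,dx=0,
\end{equation}
where $f$ and the skew matrix $E$ are smooth, compactly supported in $\omega$, and zero near the ends of the time interval. Its \emph{torque} is the skew matrix $\iint x\wedge f\,dx\,dt$. Forced solutions can be concatenated, and their torques add.

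Suppose that a smooth divergence-free $Y^a$ satisfies \eqref{forced} up to an error $g$. Let $Y$ be the exact solution with the same $f$, $E$ and initial datum. The standard $H^3$ energy estimate for $r=Y-Y^a$, in which the top-order transport terms cancel, reads
\begin{equation}\label{H3}
\tfrac{d}{dt}\norm r_{H^3}\leq C\big(\norm{Y^a}_{H^4}+\norm r_{H^3}\big)\norm r_{H^3}+\norm g_{H^3}.
\end{equation}
Consequently, if $Y^a$ is bounded in $L^1H^4$ and $g\to0$ in $L^1H^3$, then $Y$ is smooth on the whole interval and $r\to0$ in $L^\infty H^3$.

Let $\mathcal G$ be the even periodic solution of $\Delta\mathcal G=\delta_0-1$ with zero mean. It is analytic outside $\Z^d$. For $|x|<1$, it is the sum of the radial fundamental solution and an analytic function. The Leray projection is $\PP F=F-\nabla\mathcal G*\dv F$. We set
\[
\mathcal F=\Big\{F\in C_c^\infty(\omega;\R^d):\int F=0\Big\}.
\]

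\paragraph{Step 1: approaching $Y^1$ by a forced solution.}
For every $x\in\T^d$, the vectors $\PP F(x)$, $F\in\mathcal F$, span $\R^d$. For $x=0$ it suffices to take divergence-free $F$. For $x\neq0$, suppose that $e\neq0$ is orthogonal to all of them. Taking $F$ supported near $0$, we find that $\nabla(e\cdot\nabla\mathcal G)$ is constant near $x$. By analyticity it is constant on $\T^d\setminus\{0\}$, which contradicts the singularity of $\mathcal G$.

The group generated by the flows of the fields $\PP F$ therefore has open orbits, and so acts transitively on $\T^d$. By compactness, there is a finite open cover $(\mathcal V_j)$ of $\T^d$ such that each $\mathcal V_j$ is mapped into $\omega$ by an element of this group. For each $j$ in turn, we run the corresponding flows, pause, and run them backwards. This gives a field
\[
U(s,x)=\sum_l\vartheta_l(s)\,\PP F_l(x),\qquad\vartheta_l\in C_c^\infty(0,1),\quad F_l\in\mathcal F,
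\]
whose flow is the identity at $s=1$. During the $j$-th pause, an open interval $I_j\Subset(0,1)$, we have $U=0$ and the flow maps $\mathcal V_j$ into $\omega$.

Let $\mathsf S_s$ and $\mathsf T_s$ be the solution operators of
\[
\partial_s\mathsf m+2(W\mathsf m)U+\nabla(\mathsf m\cdot U)=0\qquad\text{and}\qquad\partial_s\mathsf b+\dv(\mathsf b\wedge U)=0,\quad\dv\mathsf b=0.
\]
They are the push-forwards of one-forms and of vector fields by the flow. In particular they move supports with the flow, and $\mathsf S_1=\mathsf T_1=\operatorname{Id}$.

Let $(\zeta_j)$ be a smooth partition of unity subordinate to $(\mathcal V_j)$. Let $\beta_j$ increase from $0$ to $1$, with $\beta_j'\in C_c^\infty(I_j)$. Fix $\chi_0\in C_c^\infty(\omega)$ with $\int\chi_0=1$. By \eqref{DW}, $B^1-B^0=\dv\Lambda$ with $\Lambda=2W\Delta^{-1}(B^1-B^0)$. Define
\begin{gather*}
\mathsf m(s)=\mathsf S_s\Big(u^0+\sum_j\beta_j(s)\zeta_j(u^1-u^0)\Big),\qquad v=\PP\Big(\mathsf m-\chi_0\int(\mathsf m-u^0)\,dx\Big),\\
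\mathsf b(s)=\mathsf T_s\Big(B^0+\sum_j\beta_j(s)\dv(\zeta_j\Lambda)\Big).
\end{gather*}
The pair $(v,\mathsf b)$ is divergence free, has constant mean, and goes from $Y^0$ to $Y^1$.

Write $\equiv$ for equality modulo gradients and fields in $C_c^\infty((0,1)\times\omega)$. We have $(w\cdot\nabla)w=2(Ww)w+\frac12\nabla|w|^2$ for every $w$, and $WU$ is supported in $\omega$. Hence $\partial_sU\equiv\Delta U\equiv(U\cdot\nabla)U\equiv0$ and
\[
\partial_sv+(U\cdot\nabla)v+(v\cdot\nabla)U\equiv\partial_s\mathsf m+2(W\mathsf m)U\equiv\sum_j\beta_j'\,\mathsf S_s\big(\zeta_j(u^1-u^0)\big)\equiv0.
\]
Likewise $\partial_s\mathsf b+\dv(\mathsf b\wedge U)=\sum_j\beta_j'\,\mathsf T_s\dv(\zeta_j\Lambda)$. On $I_j$, the field $\mathsf T_s\dv(\zeta_j\Lambda)$ is independent of $s$, divergence free and compactly supported in the ball $\omega$. By the Poincar\'e lemma with compact supports, it is the divergence of a skew matrix in $C_c^\infty(\omega)$.

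It follows that $Y^a(t)=(\eps^{-1}U+v,\mathsf b)(t/\eps)$ satisfies the equation in \eqref{forced} on $[0,\eps]$, up to the error
\[
g=-(\nu\Delta v,\mu\Delta\mathsf b)+\dv\cT\big((v,\mathsf b),(v,\mathsf b)\big).
\]
The force has zero integral, because $Y^a$ has constant mean and $g$ has zero mean. Now $Y^a$ is bounded in $L^1H^4$ and $g=O(\eps)$ in $L^1H^3$. By \eqref{H3}, a forced solution joins $Y^0$ to a state arbitrarily close to $Y^1$, in arbitrarily short time.

\paragraph{Step 2: cancelling the torque.}
Let $F\in\mathcal F$, and let $\vartheta(t)=\eps^{-1/2}\vartheta_0(t/\eps)$ with $\vartheta_0\in C_c^\infty(0,1)$ and $\int\vartheta_0^2=1$. The pair $(\vartheta\PP F,0)$ is a forced solution, with $E=0$ and
\[
f=\vartheta'F-\nu\vartheta\Delta F+2\vartheta^2(WF)\PP F.
\]
Its torque does not depend on $\eps$, and equals
\[
\mathcal Q(F)=\int x\wedge\big(2(WF)\PP F\big)\,dx.
\]
For any smooth divergence-free state $Y_*$, the function $Y_*+(\vartheta\PP F,0)$ solves the same equation up to an error $O(\eps^{1/2})$ in $L^1H^3$. By \eqref{H3}, we can thus add $\mathcal Q(F)$ to the torque, in arbitrarily short time and with an arbitrarily small change of state.

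We claim that every skew matrix is a finite sum of values of $\mathcal Q$. These sums form a convex cone. If the claim fails, this cone lies in a closed half-space, so there is a skew matrix $S\neq0$ with
\[
\int Sx\cdot2(WF)\PP F\,dx\geq0\qquad\text{for all }F\in\mathcal F.
\]
The rotated fields $F_s(x)=e^{-sS}F(e^{sS}x)$ belong to $\mathcal F$ and satisfy $\partial_sF_s=2(WF_s)Sx+\nabla(F_s\cdot Sx)$. Hence
\[
\frac12\frac{d}{ds}\norm{\PP F_s}_{L^2}^2=-\int Sx\cdot2(WF_s)\PP F_s\,dx\leq0.
\]
Since $d\leq3$, the map $s\mapsto e^{sS}$ is periodic, so $\norm{\PP F_s}_{L^2}$ is constant. On the other hand,
\[
\norm{\PP F_s}_{L^2}^2=\norm F_{L^2}^2+\iint\mathcal G\big(e^{-sS}(x-x')\big)\dv F(x)\dv F(x')\,dx\,dx'.
\]
Let $\mathcal K(x)=Sx\cdot\nabla\mathcal G(x)$ on $\R^d$. This function is even. It is analytic outside $\Z^d\setminus\{0\}$, because the singularity of $\mathcal G$ at $0$ is radial. Differentiating at $s=0$, we get
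\[
\iint\mathcal K(x-x')\dv F(x)\dv F(x')\,dx\,dx'=0\qquad(F\in\mathcal F).
\]
We polarize this identity and use fields $F=(\partial_j\phi)\mathbf e_i$ with $\phi\in C_c^\infty(\omega)$. It follows that all fourth derivatives of $\mathcal K$ vanish near $0$, so $\mathcal K$ is a polynomial by analyticity. But $\mathcal K$ is unbounded near any $x_0\in\Z^d$ with $Sx_0\neq0$. This contradiction proves the claim.

Appending finitely many such pieces to the solution of Step 1, we obtain a forced solution $Y=(u,B)$ on some $[0,t_1]$, $t_1<\theta$. It has zero torque, and $\norm{Y(t_1)-Y^1}_V<\theta$.

\paragraph{Step 3: writing the force as a stress.}
So far the torque vanishes only after integration in time. We store the excess in a vortex inside $\omega$. Set
\[
\Sigma(t)=-\frac12\int_0^t\!\!\int x\wedge f\,dx\,dt',\qquad w=\Sigma(t)\nabla\chi_0.
\]
The field $w$ is divergence free and compactly supported in $(0,t_1)\times\omega$. It satisfies $\int w\,dx=0$ and $\int x\wedge w\,dx=2\Sigma$. So $\widetilde f=f+\partial_tw$ satisfies $\int\widetilde f\,dx=0$ and $\int x\wedge\widetilde f\,dx=0$ at each time.

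Bogovski\u{\i}'s operator is a linear right inverse of the divergence. It maps functions in $C_c^\infty(\omega)$ with zero integral to fields in $C_c^\infty(\omega)$, and preserves smooth dependence on a parameter \cite[Section III.3]{Gal11}. It gives $\widetilde f=\dv\Psi$, and the matrix $\int\Psi_{ij}=-\int x_j\widetilde f_i$ is symmetric. We can therefore apply it again and write $\frac12(\Psi_{ij}-\Psi_{ji})=\sum_k\partial_k\Upsilon_{ijk}$, with $\Upsilon_{ijk}=-\Upsilon_{jik}$. The symmetric matrix
\[
\widetilde R_{ij}=\tfrac12(\Psi_{ij}+\Psi_{ji})+\sum_k\partial_k(\Upsilon_{ikj}+\Upsilon_{jki})
\]
satisfies $\dv\widetilde R=\widetilde f$. Then $Y^\sharp=(u+w,B)$ has the required properties, with
\[
R=\widetilde R-2\nu Dw+u\otimes w+w\otimes u+w\otimes w
\]
and with $E$ replaced by $E+B\wedge w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
Let $\eps_{j_0}$ be the radius found in Section \ref{s3}. We first take $E=0$. The strong solution exists up to some time $t_0\in(0,T/4)$, and $Y(t_0)$ is smooth by parabolic regularity. We apply Proposition \ref{approx} from time $t_0$, with $Y^0=Y(t_0)$, $Y^1=\oY(t_0)$ and $\theta$ small. We obtain $Y^\sharp$, $R$ and $E$ on $I=[t_0,t_1]$, with
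\[
t_1<T/2,\qquad\|Y^\sharp(t_1)-\oY(t_1)\|_V<\eps_{j_0}/2.
\]

Write $R=\sum_kr_k\,e_k\otimes e_k$ with $r_k\in C_c^\infty((t_0,t_1)\times\omega)$. Take $\chi\in C_c^\infty((t_0,t_1)\times\omega)$ equal to $1$ on the supports of the $r_k$, and a constant $r_*>\max_k\norm{r_k}_{L^\infty}$. The amplitudes $a_k=\chi\sqrt{r_*+r_k}$ are smooth, and \eqref{sum} gives
\[
R(a)=R+(2d-1)r_*\chi^2\operatorname{Id}.
\]
Thus $\dv R(a)$ and $\dv R$ differ by a gradient. Proposition \ref{root} with $m=1$ gives, for every $\sigma\geq1$, fields $\Theta$ and $E_1$ such that
\[
\|\Pi\cN(Y^\sharp+\Theta)-(0,\dv(E+E_1))\|_{L^2(I;H)}\leq C/\sigma,\qquad
\norm\Theta_{L^\infty}+\sigma^{-1}\norm{\nabla\Theta}_{L^\infty}\leq C.
\]
Here $C$ depends on $Y^\sharp$ and $a$, but not on $\sigma$. Since $\sigma(C/\sigma)^2\to0$, Lemma \ref{stab} applies for large $\sigma$. The strong solution $Y$ with control $E+E_1$ exists on $I$, and $Y-Y^\sharp-\Theta\to0$ in $L^2(I;V)$ as $\sigma\to\infty$.

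On a left neighbourhood of $t_1$ that does not depend on $\sigma$, we have $\Theta=0$, $E+E_1=0$ and $\|Y^\sharp-\oY\|_V<\eps_{j_0}/2$. For large $\sigma$, this neighbourhood therefore contains a time $t_2<T/2$ with $\norm{Y(t_2)-\oY(t_2)}_V\leq\eps_{j_0}$. From $t_2$ on we use the control of Section \ref{s3}. The resulting control is of class $C^n$ and supported in $[0,T]\times\omega$, and the solution satisfies \eqref{goal}.
\end{proof}

\end{document}
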